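\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Zm}{\mathbb{Z}}
\newcommand{\Qm}{\mathbb{Q}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mU}{\mathcal{U}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\def\lto{\longrightarrow}
\def\lmto{\longmapsto}
\def\leq{\leqslant}
\def\geq{\geqslant}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}

\title{On the exact number of Mather measures\\ of generic Lagrangian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bernard proved that the potentials for which a Tonelli Lagrangian has more than $k$ ergodic Mather measures in some cohomology class form a countably rectifiable set of codimension $k-b_1$, where $b_1$ is the first Betti number. We find the exact codimension, for every Lagrangian on every closed manifold. It is $k-g$ on the orientable surface of genus $g$, it is $k$ on the circle, and it is $k-b_1$ in all other cases. We also prove, in any dimension, a generic inequality between the dimension of a set of Mather measures and that of its set of rotation vectors. It implies that, on surfaces and on manifolds with $b_1\leq 2$, a generic autonomous Lagrangian has a unique minimizing measure in every homology class. This answers a question of Ma\~n\'e on these manifolds.
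\end{abstract}

\section{Introduction}

Throughout, $M$ is a closed connected manifold of positive dimension, and $b_1=\dim H^1(M,\Rm)$. A \textit{Tonelli Lagrangian} is a $C^2$ function $L:TM\lto\Rm$ which is superlinear in the fibers and whose fiberwise Hessian is positive definite. Its \textit{Mather measures} are the minimizers of the action $\int L\,d\mu$ among the compactly supported probability measures invariant under the Euler-Lagrange flow. They form a convex set $\mM(L)$, whose dimension is at least $k$ exactly when it contains $k+1$ ergodic measures.

Adding a closed one-form to $L$ leaves the flow unchanged, but modifies the Mather measures in a way which depends only on the cohomology class of the form. We represent the classes $c\in H^1(M,\Rm)$ by smooth closed forms, depending linearly on $c$ and denoted by the same letter. Given $p\in\{2,3,\ldots,\infty\}$, we are interested in the sets of potentials
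$$
\Sigma^p_k(L)=\{V\in C^p(M):\ \dim\mM(L-V+c)\geq k\ \text{ for some } c\in H^1(M,\Rm)\}.
$$

Ma\~n\'e \cite{Mane96} showed that, when $c$ is fixed, a generic potential gives a single Mather measure. Bernard and Contreras \cite{BC} treated all classes at once, and proved that $\Sigma^p_k(L)$ is meager for $k>b_1$. Bernard then measured the size of this set by a notion of codimension, which we recall in Section \ref{small}:

\begin{thm}[Bernard \cite{B}]\label{bernard}
For $k>b_1$, the set $\Sigma^p_k(L)$ is countably rectifiable of codimension $k-b_1$ in $C^p(M)$.
\end{thm}

Our first result gives the exact codimension. Let us set
$$
r(M)=\begin{cases}
0&\text{if $M$ is the circle,}\\
g=b_1/2&\text{if $M$ is an orientable surface of genus $g$,}\\
b_1&\text{otherwise.}
\end{cases}
$$

\begin{thm}\label{main}
Let $L$ be a Tonelli Lagrangian on $M$, let $p\in\{2,3,\ldots,\infty\}$, and let $r=r(M)$.
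\begin{enumerate}
\item For each $k>r$, the set $\Sigma^p_k(L)$ is countably rectifiable of codimension $k-r$ in $C^p(M)$.
\item For each $k\geq r$, there is a linear subspace $T\subset C^p(M)$ of dimension $k-r$ such that $\Sigma^p_k(L)+T$ has non-empty interior. As a consequence, $\Sigma^p_k(L)$ is not countably rectifiable of codimension $k-r+1$.
\end{enumerate}
\end{thm}

Thus a generic potential gives at most $1+r(M)$ ergodic Mather measures in each cohomology class. Whatever $L$ is, there is an open set of potentials which give at least this many in some class. On orientable surfaces, the bound $2g+1$ of \cite{BC,B} is replaced by the optimal bound $g+1$. When $r(M)=b_1$, the first point is Theorem \ref{bernard}, and the second point says that it cannot be improved for any Lagrangian.

Our second result refines the generic bound in all dimensions by taking rotation vectors into account. The rotation vector $\rho(\mu)\in H_1(M,\Rm)$ of an invariant measure is defined by $c\cdot\rho(\mu)=\int c\,d\mu$. We denote by $\mM_h(L)$ the set of measures which minimize the action among the invariant measures of rotation vector $h$. For a fixed $h$, this set is generically a single point, see \cite{Mane96}. Ma\~n\'e asked in \cite{Mane95} whether, for a generic Lagrangian, this holds for all $h$ simultaneously. The question is recorded in \cite[Section 1.3]{MsH}, where \cite{BC} is given as the best partial answer.

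A subspace of $H_1(M,\Rm)$ is \textit{rational} if it is spanned by integer classes. The \textit{rank} $\rk A$ of a subset $A\subset H_1(M,\Rm)$ is the dimension of the smallest rational subspace containing it, so that $\rk A\leq b_1$. We call a set of potentials \textit{negligible} if it is both Baire-meager and Aronszajn-null. Its complement is then residual and prevalent.

\begin{thm}\label{rotation}
Let $L$ be a Tonelli Lagrangian on $M$, and let $p\in\{2,3,\ldots,\infty\}$. The following holds for all $V\in C^p(M)$ outside a negligible set. For each $c\in H^1(M,\Rm)$ and each convex set $\Delta\subset\mM(L-V+c)$, either $\rho$ is one-to-one on $\Delta$, or
\begin{equation}\label{ineq}
2\dim\Delta-\dim\rho(\Delta)<\rk\rho(\Delta).
\end{equation}
\end{thm}

The first alternative implies $\dim\Delta\leq b_1$, and the second implies $\dim\Delta\leq b_1-2$. So Theorem \ref{rotation} contains the generic bound $\dim\mM(L-V+c)\leq b_1$ of \cite{BC}. Here is its application to Ma\~n\'e's question:

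\begin{cor}\label{mane}
For all $V\in C^p(M)$ outside a negligible set, the following hold.
\begin{enumerate}
\item If $M$ is a surface, orientable or not, or if $b_1\leq2$, then $\mM_h(L-V)$ is a single measure for every $h\in H_1(M,\Rm)$.
\item On any manifold, $\mM_h(L-V)$ is a single measure for every $h$ of rank at most $2$, and has dimension less than $(\rk h)/2$ for every other $h$.
\end{enumerate}
\end{cor}

We do not settle the question for classes of rank at least three on manifolds of dimension at least three. The reason is explained at the end of Section \ref{abstract}.

Some results in this direction were known on surfaces. On orientable surfaces, Massart \cite{Ms03} obtained generic uniqueness for an open and dense subset of the classes of rank one. On the two-torus, Cheng and Zhou \cite{CZ} and Kaloshin and Zhang \cite[Appendix A]{KZ} showed that there are generically at most two minimal periodic orbits in a given integer class, for each energy in a given interval. The observation of \cite{CZ} that the method of \cite{BC} can be used with fewer than $b_1$ parameters is close to our use of rational subspaces. Our lower bound follows the idea of Hedlund's example \cite{He}, which was used to produce polyhedral stable norms in \cite{BB} and, on non-orientable surfaces, in \cite{BM}.

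Section \ref{small} collects the notions of small sets. Section \ref{abstract} contains the convex analysis. It shows that the potentials for which two Mather measures share a rotation vector are critical values of countably many $C^{1,1}$ maps. Section \ref{surfaces} deals with flows on surfaces. The statements above are proved in Section \ref{proofs}.

\section{Small sets in Frechet spaces}\label{small}

The following definitions are those of \cite{B}, where they were inspired by \cite{Z08}.

\begin{defn}\label{rect}
A subset of a Banach space $B$ is a Lipschitz graph of codimension $d$ if it has the form $\{x+g(x):x\in D_1\}$. Here $B=D\oplus T$ with $D$ closed and $\dim T=d$, the set $D_1$ is contained in $D$, and $g:D_1\lto T$ is Lipschitz.

A subset of a Frechet space is a Lipschitz graph of codimension $d$ if some continuous linear map with dense range in a Banach space sends it onto a Lipschitz graph of codimension $d$.

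A subset of a Frechet space $F$ is rectifiable of codimension $d$ if it is contained in $P(A_1)$, where $P:F_1\lto F$ is a continuous linear surjection of Frechet spaces with kernel of finite dimension $m$, and $A_1\subset F_1$ is a Lipschitz graph of codimension $d+m$. It is countably rectifiable of codimension $d$ if it is a countable union of such sets.
\end{defn}

A subset $A$ of a separable Frechet space is \textit{Aronszajn-null} if the following holds for every sequence $(g_i)$ with dense linear span: $A$ is covered by Borel sets $A_i$ such that $A_i$ meets each line directed by $g_i$ in a set of zero Lebesgue measure. Such a set has a prevalent complement.

We use two facts from \cite[Sections 2 and 3]{B}. A countably rectifiable set of codimension $d+1$ is countably rectifiable of codimension $d$. A countably rectifiable set of positive codimension in a separable Frechet space is negligible. We shall also need the following criterion.

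\begin{lem}\label{criterion}
Let $A\subset C^p(M)$. Assume that, for each countable set $\mD\subset C^p(M)$ which is dense in $C(M)$, the set $A$ is covered by countably many $F_\sigma$ sets $Z$ with the following property: there is a non-zero finite dimensional space $T$, spanned by elements of $\mD$, each translate of which meets $Z$ in a set of zero Lebesgue measure. Then $A$ is negligible.
\end{lem}

\begin{proof}
Each $Z$ is an $F_\sigma$ set with empty interior, so $A$ is meager. Given a sequence $(g_i)$ with dense span, take for $\mD$ the set of its rational linear combinations. Each space $T$ is then contained in the span of $g_1,\ldots,g_l$ for some $l$. By Fubini's theorem, $Z$ has zero measure in each translate of this span. It is therefore a union of Borel sets $Z_1,\ldots,Z_l$, where $Z_i$ has zero measure on each line directed by $g_i$, see \cite[Proposition 6.29]{BL}. It remains to take, for each $i$, the union of the countably many sets $Z_i$.
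\end{proof}

The next lemma is a case of the version of Sard's theorem due to Bates \cite{Bates}. We include its short proof.

\begin{lem}\label{sard}
Let $\Psi:\Rm^m\lto\Rm^j$ be a $C^1$ map with Lipschitz differential, where $j\geq1$ and $m\leq 2j$. Then $\Psi(\{d\Psi=0\})$ has zero Lebesgue measure.
\end{lem}

\begin{proof}
Adding dummy variables, we assume that $m=2j$. Let $C$ be the intersection of $\{d\Psi=0\}$ with a closed unit cube. Consider the compact sets
$$
C_{\epsilon,l}=\{x\in C:\ |\Psi(x')-\Psi(x)|\leq\epsilon|x'-x|^2\ \text{ whenever }|x'-x|\leq1/l\},
$$
which increase with $l$. A small cube of side $\sigma$ which meets $C_{\epsilon,l}$ is sent into a ball of radius $\epsilon m\sigma^2$. The volume of this ball is $\kappa\epsilon^j\sigma^{m}$, where $\kappa$ depends only on $j$. Hence, in terms of outer measures,
$$
|\Psi(E)|\leq\kappa\epsilon^j|E|\qquad\text{for all }E\subset C_{\epsilon,l}.
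$$
When $\epsilon$ is a Lipschitz constant of $d\Psi$, we have $C_{\epsilon,l}=C$. So the null subsets of $C$ have null images. By Rademacher's theorem, almost every $x\in C$ is a density point of $C$ at which $d\Psi$ is differentiable. The second differential vanishes at such a point, so $x\in\bigcup_lC_{\epsilon,l}$ for every $\epsilon>0$. It follows that $|\Psi(C)|\leq\kappa\epsilon^j$ for every $\epsilon>0$.
\end{proof}

\section{Minimizers with a common rotation vector}\label{abstract}

We fix a Riemannian metric on $M$ and set $K_n=\{(x,v)\in TM:\|v\|_x\leq n\}$. A compactly supported probability measure $\mu$ on $TM$ is \textit{closed} if $\int df\,d\mu=0$ for all smooth functions $f$ on $M$. By approximation, the same then holds for all $C^1$ functions. The closed measures supported in $K_n$ form a convex and weakly compact set $\mC_n$. The formula $c\cdot\rho(\mu)=\int c\,d\mu$ defines a continuous affine map $\rho:\mC_n\lto H_1(M,\Rm)$.

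In this section, $L$ can be any continuous function on $TM$.

\begin{defn}
The potential $V\in C^p(M)$ is of type $(k,s,w)$ if there exist an integer $n$, a class $c$ and a $k$-dimensional simplex $\Delta\subset\mC_n$ such that:
\begin{itemize}
\item the elements of $\Delta$ minimize $\int(L-V+c)\,d\mu$ on $\mC_n$;
\item distinct elements of $\Delta$ have distinct projections on $M$;
\item the convex set $\rho(\Delta)$ has dimension $s$, and is contained in a rational subspace of dimension $w$.
\end{itemize}
\end{defn}

\begin{thm}\label{type}
Let $A\subset C^p(M)$ be the set of potentials of type $(k,s,w)$, where $s\leq w$.
\begin{enumerate}
\item If $k>w$, then $A$ is countably rectifiable of codimension $k-w$.
\item If $k>s$ and $2k-s\geq w$, then $A$ is negligible.
\end{enumerate}
\end{thm}

The proof combines two classical devices. We cut $\Delta$ by rational affine subspaces, as in the study of the singular points of convex functions (see \cite{Z79} and the appendix of \cite{BC}). We then apply Moreau's quadratic regularization in the remaining variables.

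In both cases of the theorem we have $k>s$. Let us set
$$
j=k-s\geq1,\qquad m=w-s\geq0 .
$$
We fix a countable set $\mD\subset C^p(M)$ which is dense in $C(M)$, and a basis of each rational subspace. A \textit{datum} consists of:
\begin{itemize}
\item an integer $n$ and a rational subspace $W$ of dimension $w$;
\item a choice of $s$ of the coordinates of $W$, which we write $\lambda':W\lto\Rm^s$, the other coordinates being $\lambda'':W\lto\Rm^m$;
\item functions $f=(f_1,\ldots,f_j)\in\mD^j$;
\item points $a\in\Qm^s$ and $q_0\in\Qm^j$, and a rational number $\theta>0$.
\end{itemize}
We set $q_i=q_0+\theta e_i$, where $e_1,\ldots,e_j$ is the standard basis of $\Rm^j$. We require that the compact convex sets
$$
\mQ_i=\Big\{\mu\in\mC_n:\ \rho(\mu)\in W,\ \ \lambda'(\rho(\mu))=a,\ \ \int f\,d\mu=q_i\Big\},\qquad 0\leq i\leq j,
$$
are not empty. There are countably many data.

Given a datum, we write $y(\mu)=\lambda''(\rho(\mu))$. For $(z,V)\in\Rm^m\times C(M)$, we define
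\begin{equation}\label{G}
G_i(z,V)=\min_{\mu\in\mQ_i}\Big(\int(L-V)\,d\mu+\frac12|y(\mu)|^2-z\cdot y(\mu)\Big).
\end{equation}

\begin{lem}\label{regular}
The function $G_i$ is concave and Lipschitz. It is differentiable in $z$, and $\partial_zG_i(z,V)=-y(\mu)$ for each minimizer $\mu$ in \eqref{G}. This derivative is continuous in $(z,V)$ and $1$-Lipschitz in $z$.
\end{lem}

\begin{proof}
The first claim holds because $G_i$ is a minimum of affine functions of $(z,V)$ with bounded slopes. Let $\mu$ and $\mu'$ be minimizers for $(z,V)$ and $(z',V')$, and set $y=y(\mu)$, $y'=y(\mu')$. Differentiating along the segment $[\mu,\mu']\subset\mQ_i$ at its two ends, we get
\begin{align*}
\int(L-V)\,d(\mu'-\mu)+(y-z)\cdot(y'-y)&\geq0,\\
\int(L-V')\,d(\mu-\mu')+(y'-z')\cdot(y-y')&\geq0.
\end{align*}
The sum of these inequalities gives
$$
|y'-y|^2\leq|z'-z|\,|y'-y|+2\|V'-V\|_\infty .
$$
So $y$ depends only on $(z,V)$, continuously, and it is $1$-Lipschitz in $z$. Finally, when $V'=V$ we have
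$$
-y'\cdot(z'-z)\leq G_i(z',V)-G_i(z,V)\leq-y\cdot(z'-z),
$$
which gives the derivative.
\end{proof}

We associate to the datum the map
$$
\Phi=(G_0-G_1,\ldots,G_0-G_j):\Rm^m\times C(M)\lto\Rm^j
$$
and the set
$$
Z=\{V\in C^p(M):\ \Phi(z,V)=0\text{ and }\partial_z\Phi(z,V)=0\text{ for some }z\in\Rm^m\}.
$$
For $t\in\Rm^j$, we have $G_i(z,V+t\cdot f)=G_i(z,V)-t\cdot q_i$, and therefore
\begin{equation}\label{shift}
\Phi(z,V+t\cdot f)=\Phi(z,V)+\theta t .
\end{equation}
In particular, the functions $f_1,\ldots,f_j$ span a space $T$ of dimension $j$.

\begin{lem}\label{cover}
Each potential of type $(k,s,w)$ belongs to the set $Z$ of some datum.
\end{lem}

\begin{proof}
Let $n$, $c$, $\Delta$ and a rational subspace $W\supset\rho(\Delta)$ be given by the definition of the type. Let $E$ be the $k$-dimensional space of signed measures spanned by the differences of elements of $\Delta$. Since $\rho(E)\subset W$ has dimension $s$, we can choose $\lambda'$ to be one-to-one on $\rho(E)$.

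The space $E_0=E\cap\ker\rho$ has dimension $j$. Its non-zero elements have non-zero projections on $M$, and $\mD$ is dense in $C(M)$. So there exists $f\in\mD^j$ such that $\nu\lmto\int f\,d\nu$ is an isomorphism from $E_0$ onto $\Rm^j$. The map
$$
\Theta(\mu)=\Big(\lambda'(\rho(\mu)),\int f\,d\mu\Big)
$$
is then an isomorphism from $E$ onto $\Rm^s\times\Rm^j$, and $\Theta(\Delta)$ has non-empty interior. We can thus choose $a$, $q_0$ and $\theta$ in such a way that $(a,q_i)=\Theta(\nu_i)$ with $\nu_i\in\Delta$, for $0\leq i\leq j$. This defines a datum, and $\nu_i\in\mQ_i$. The measures $\nu_i$ all have the same rotation vector, because $\lambda'$ is one-to-one on $\rho(E)$. Let $\bar y$ be the common value of the $y(\nu_i)$.

We write the restriction of $c$ to $W$ as $c'\cdot\lambda'+c''\cdot\lambda''$, and we set $z=\bar y-c''$. For $\mu\in\mQ_i$, the quantity minimized in \eqref{G} is equal to
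$$
\int(L-V+c)\,d\mu+\frac12|y(\mu)-\bar y|^2-c'\cdot a-\frac12|\bar y|^2 .
$$
The measure $\nu_i$ minimizes each of the first two terms, and the resulting value does not depend on $i$. Hence $\Phi(z,V)=0$. By Lemma \ref{regular}, we have $\partial_zG_i(z,V)=-\bar y$ for each $i$, hence $\partial_z\Phi(z,V)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{type}]
Let us consider a datum, and a closed complement $D$ of $T$ in $C(M)$. By \eqref{shift}, the zero set of $\Phi$ is
$$
\big\{\big(z,V-\theta^{-1}\Phi(z,V)\cdot f\big):\ (z,V)\in\Rm^m\times D\big\}.
$$
This is a Lipschitz graph of codimension $j$ in $\Rm^m\times C(M)$. Its intersection with the dense subspace $\Rm^m\times C^p(M)$ is thus a Lipschitz graph of codimension $j$ in this Frechet space. The projection of this intersection on $C^p(M)$ contains $Z$. When $k>w$, we conclude that $Z$ is rectifiable of codimension $j-m=k-w$. The first point follows from Lemma \ref{cover}.

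The inequality $2k-s\geq w$ means that $m\leq2j$. The set $Z$ is an $F_\sigma$ set, since $\Phi$ and $\partial_z\Phi$ are continuous and $\Rm^m$ is $\sigma$-compact. By \eqref{shift}, we have $V+t\cdot f\in Z$ if and only if $-\theta t$ is the value of $\Phi(\cdot,V)$ at a point where its differential vanishes. By Lemmas \ref{regular} and \ref{sard}, these values of $t$ form a null set. Since $\mD$ was arbitrary, the second point follows from Lemmas \ref{cover} and \ref{criterion}.
\end{proof}

The graphs in this proof are better than Lipschitz: their components are differences of concave functions, as in \cite{Z79}. Sard's theorem for such maps on the plane is studied in \cite{PZ}.

Two minimizers with the same rotation vector $h$ correspond to $j=1$ and $m=\rk h$. Lemma \ref{sard} is false for $j=1$ and $m\geq3$, by Whitney's example \cite{W}. This is why our answer to Ma\~n\'e's question stops at rank two in general. On surfaces, the topology provides the missing information.

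\section{Invariant measures of flows on surfaces}\label{surfaces}

Let $Y$ be a Lipschitz vector field on a closed connected surface $S$, with flow $\varphi_t$. An invariant probability measure $\nu$ has a rotation vector, given by $c\cdot\rho(\nu)=\int c(Y)\,d\nu$. We call $\nu$ \textit{periodic} if it is carried by one closed orbit or by one zero of $Y$. Its rotation vector is then a multiple of an integer class.

The next statement is essentially due to Katok \cite{K}. In Mather theory, its second point goes back to Carneiro \cite{Ca}, and \cite[Proposition 2.1]{CMP} is related to the first. We give a proof because we can assume neither that $Y$ is smooth nor that its zeros are isolated.

\begin{prop}\label{katok}
Let $\nu_0,\ldots,\nu_k$ be distinct ergodic invariant probability measures.
\begin{enumerate}
\item If $\sum a_i\rho(\nu_i)=0$, then $a_i=0$ for each $i$ such that $\nu_i$ is not periodic.
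\item If $S$ is orientable of genus $g$, then the classes $\rho(\nu_i)$ span a space of dimension at most $g$.
\end{enumerate}
\end{prop}

\begin{proof}
A point is \textit{typical} for an ergodic measure $\nu$ if it belongs to $\supp\nu$ and if its forward orbit is equidistributed with respect to $\nu$. Almost every point is typical, and typical points are recurrent. Suppose that the orbit of a typical point is closed up at time $t$ by a path of bounded length. Then the class of the resulting loop, divided by $t$, tends to $\rho(\nu)$ as $t\to\infty$. Note also that an orbit which is neither closed nor a point has zero measure for every invariant probability measure.

We first assume that $S$ is oriented and that $\nu_0$ is not periodic. Let $I$ be the interior of a small smooth compact arc $\bar I$, transverse to $Y$, such that $I$ meets $\supp\nu_0$. For small $\tau>0$, the map $(t,x)\lmto\varphi_t(x)$ is one-to-one on $[0,\tau)\times\bar I$. We define finite measures on $I$ by
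$$
\sigma_i(J)=\tau^{-1}\nu_i\big(\varphi_{[0,\tau)}(J)\big).
$$
The measure $\sigma_0$ is not zero, and it has no atoms because $\nu_0$ is not periodic. Distinct ergodic measures are carried by disjoint invariant sets, so $\sigma_i$ is singular with respect to $\sigma_0$ for $i\geq1$.

Let $x$ be typical for $\nu_0$, and let $O$ be the intersection of its forward orbit with $I$. If $J\subset I$ is an open arc with $\sigma_0(J)>0$, then this orbit enters the open set $\varphi_{(0,\tau)}(J)$ infinitely often. Hence $O$ is infinite, and its closure contains $\supp\sigma_0$.

Let $J\subset I$ be an open arc with endpoints in $O$. Let $\gamma$ be the loop made of $J$ and of the piece of orbit which joins these endpoints. We claim that the intersection numbers satisfy
\begin{equation}\label{inter}
[\gamma]\cdot\rho(\nu_i)=\pm\sigma_i(J),\qquad0\leq i\leq k,
\end{equation}
with a sign independent of $i$. Indeed, $\bar I$ and the full orbit of $x$ have zero $\nu_i$-measure. We can thus choose, outside these two sets, a point $x_i$ which is typical for $\nu_i$ and whose orbit crosses $J$ with frequency $\sigma_i(J)$. The latter holds almost everywhere, by Birkhoff's theorem for the set $\varphi_{[0,\tau)}(J)$. By recurrence, we can close up arbitrarily long pieces of the orbit of $x_i$ inside a small disk disjoint from $\gamma$. The loops so obtained meet $\gamma$ only when they cross $J$. These crossings are transverse, and they all have the same sign because $S$ is oriented. Dividing by the time, we obtain \eqref{inter}.

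Assume now that $\sum a_i\rho(\nu_i)=0$, and set $\sigma=\sum_{i\geq1}|a_i|\sigma_i$. By \eqref{inter}, we have
$$
|a_0|\,\sigma_0(J)\leq\sigma(J)
$$
for each open arc $J$ with endpoints in $O$. All but countably many points of $\supp\sigma_0$ are accumulated from both sides by $\supp\sigma_0$, hence by $O$. There is a compact set $K$ of such points with $\sigma_0(K)>0$ and $\sigma(K)=0$. Given a neighborhood $U$ of $K$ in $I$, we cover $K$ by finitely many open arcs contained in $U$ with endpoints in $O$. Their union is a disjoint union of arcs of the same kind, so $|a_0|\sigma_0(K)\leq\sigma(U)$. Since $\sigma(U)$ is arbitrarily small, $a_0=0$. This proves the first point on orientable surfaces.

Let us next fix one endpoint $x'$ of $J$ in \eqref{inter}, and take $\varphi_t(x')\in O$ as the other, with $t\to\infty$. Then $[\gamma]/t$ tends to $\rho(\nu_0)$, while $\sigma_i(J)$ stays bounded. Hence $\rho(\nu_0)\cdot\rho(\nu_i)=0$. The rotation vectors of two periodic measures also have zero intersection, since distinct orbits are disjoint. The classes $\rho(\nu_i)$ therefore span an isotropic subspace for the intersection form, and the second point follows.

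Finally, assume that $S$ is not orientable. We lift $Y$ to the orientation cover, and we lift each $\nu_i$ to the probability measure $\tilde\nu_i$ invariant under the deck involution. Averaging closed forms under this involution shows that $\sum a_i\rho(\nu_i)=0$ implies $\sum a_i\rho(\tilde\nu_i)=0$. Each $\tilde\nu_i$ is either ergodic or the mean of two ergodic measures. These components project to $\nu_i$, so they are all distinct, and they are not periodic if $\nu_i$ is not. The orientable case applies to them.
\end{proof}

\section{Application to Lagrangian systems}\label{proofs}

For a Tonelli Lagrangian $L$, we denote by $-\alpha(L)$ the action of its Mather measures. The \textit{Mather set} is the closure of the union of their supports. We use the following classical results.

\begin{itemize}
\item[(M1)] The Mather set is compact and invariant, and it lies in the graph of a Lipschitz vector field $Y$ on $M$. The ergodic components of a Mather measure are Mather measures. See \cite{Mather}.
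\item[(M2)] For each $h$, the set $\mM_h(L)$ is not empty, and there is a class $c$ such that $\mM_h(L)=\{\mu\in\mM(L+c):\rho(\mu)=h\}$. See \cite{Mather}.
\item[(M3)] The Mather measures are exactly the minimizers of the action among all compactly supported closed measures. See \cite{Mane96,Ba,FS}.
\item[(M4)] The energy $\partial_vL\cdot v-L$ is equal to $\alpha(L)$ on the Mather set. See \cite{Ca}.
\item[(M5)] There is a continuous function $u$ on $M$ such that
$$
u(x(t_1))-u(x(t_0))\leq\int_{t_0}^{t_1}\big(L(x,\dot x)+\alpha(L)\big)\,dt
$$
for all piecewise $C^1$ curves, with equality for the orbits of the Mather set. See \cite{F}.
\end{itemize}

By (M1), the projection on $M$ is one-to-one on $\mM(L-V+c)$. It sends ergodic Mather measures to ergodic measures of a Lipschitz vector field, and it preserves rotation vectors. Together with (M3), this shows that each simplex $\Delta\subset\mM(L-V+c)$ satisfies the first two conditions in the definition of the type, for $n$ large.

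\subsection{Upper bounds}

\begin{proof}[Proof of the first point of Theorem \ref{main}]
Let $k>r(M)$ and $V\in\Sigma^p_k(L)$. For some $c$, there are $k+1$ distinct ergodic measures $\mu_0,\ldots,\mu_k$ in $\mM(L-V+c)$. By Theorem \ref{type}, it is enough to show that $V$ is of some type $(k',s,w)$ with $k'-w\geq k-r(M)$, since there are countably many types.

When $r(M)=b_1$, we take the simplex spanned by the $\mu_i$, and $w=b_1$.

When $M$ is the circle, the vector field $Y$ of (M1) has at least two invariant probability measures, so it has a zero. All its invariant measures are then carried by its zeros. So the $\rho(\mu_i)$ vanish, and we take the same simplex with $w=0$.

When $M$ is an orientable surface of genus $g$, let $l$ be the number of the $\mu_i$ which are not periodic. The rotation vectors of the other ones span a rational subspace $W$, of dimension $w$. By the first point of Proposition \ref{katok}, the rotation vectors of the $l$ non-periodic measures are linearly independent modulo $W$. By the second point, $w+l\leq g$. The periodic measures span a simplex of dimension $k'=k-l$, and $k'-w\geq k-g$.
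\end{proof}

\begin{proof}[Proof of Theorem \ref{rotation}]
Assume that $\rho$ is not one-to-one on the convex set $\Delta\subset\mM(L-V+c)$, and that \eqref{ineq} fails. If $\Delta$ has finite dimension, we replace it by a simplex contained in it and of the same dimension. Otherwise, we replace it by a simplex contained in it and of dimension $b_1+1$. In both cases, we see that $V$ is of a type $(k,s,w)$ with $k>s$ and $2k-s\geq w$. These potentials form a negligible set by Theorem \ref{type}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mane}]
Let $V$ satisfy the conclusion of Theorem \ref{rotation}. By (M2), we can take $\Delta=\mM_h(L-V)$. We find that either this set is a point, or $2\leq2\dim\Delta<\rk h$. This proves the second point, and also the first when $b_1\leq2$.

Let $M$ be a surface. By (M2), it is enough to prove that $\rho$ is one-to-one on each set $\mM(L-V+c)$. This set has finite dimension, so it is the simplex spanned by its ergodic elements. If $\rho$ is not one-to-one on it, there are distinct ergodic elements $\mu_0,\ldots,\mu_k$ and non-zero real numbers $a_i$ such that
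$$
\sum a_i=0,\qquad\sum a_i\rho(\mu_i)=0.
$$
By Proposition \ref{katok}, all the $\mu_i$ are periodic. Let $\Delta$ be the simplex which they span, and let $s=\dim\rho(\Delta)\leq k-1$. The linear span of $\rho(\Delta)$ is rational, hence $\rk\rho(\Delta)\leq s+1$. On the other hand, $2k-s\geq s+2$. This contradicts \eqref{ineq}.
\end{proof}

\subsection{The lower bound}

The proof of the second point of Theorem \ref{main} takes the rest of the paper. We build a continuous potential for which $r$ closed curves and $k-r+1$ points are minimizing. We then show that this situation can be restored after a perturbation, by adjusting the cohomology class and $k-r$ parameters of the potential.

There exist $r=r(M)$ disjoint smooth simple closed curves $\gamma_1,\ldots,\gamma_r$ whose classes are linearly independent in $H_1(M,\Rm)$. In dimension at least three, this follows from general position. On an orientable surface, we take one curve on each handle. A non-orientable surface is a sphere with $b_1+1$ cross-caps, and we take the cores of $b_1$ of them. We parametrize $\gamma_i$ by arclength, and denote its length by $\tau_i$.

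For $i=0$ and for $r<i\leq k$, we choose distinct points outside these curves. We view them as constant curves $\gamma_i$, with $\tau_i=0$. Let $\Gamma_i$ be the image of $\gamma_i$, and let $d(x)$ be the distance from $x$ to $\Gamma_0\cup\cdots\cup\Gamma_k$. We fix $R>0$ so small that the closed $2R$-neighborhoods of the $\Gamma_i$ are disjoint tubular neighborhoods. Let $U_i$ be the closed $R$-neighborhood of $\Gamma_i$.

We now define functions $\ell_i$ on $TM$ which vanish over $U_l$ for all $l\neq i$:
\begin{itemize}
\item $\ell_0=0$.
\item For $1\leq i\leq r$, $\ell_i$ is a smooth closed one-form with $\int_{\gamma_i}\ell_i=\tau_i$. To obtain it, we start with a form whose periods on the other curves are zero. It is exact near each $U_l$, $l\neq i$, and we subtract an exact form.
\item For $r<i\leq k$, $\ell_i$ is a smooth function on $M$ equal to $1$ on $U_i$.
\end{itemize}
The space $T$ of the statement is the span of $\ell_{r+1},\ldots,\ell_k$.

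\begin{lem}\label{model}
There exist a smooth closed one-form $\omega$, a $C^1$ function $u_0$ and a continuous function $V_0$ on $M$ such that the function
$$
L_0=L-\omega-du_0-V_0
$$
satisfies $L_0(x,v)\geq d(x)$, and vanishes exactly at the points $(\gamma_i(t),\dot\gamma_i(t))$.
\end{lem}

\begin{proof}
The covector $p_i(t)=\partial_vL(\gamma_i(t),\dot\gamma_i(t))$ is $C^1$ in $t$. Since the classes of $\gamma_1,\ldots,\gamma_r$ are independent, there is a smooth closed form $\omega$ with $\int_{\gamma_i}\omega=\int_0^{\tau_i}p_i\cdot\dot\gamma_i\,dt$ for $1\leq i\leq r$. Set $\xi_i(t)=p_i(t)-\omega_{\gamma_i(t)}$. For small vectors $\zeta$ normal to $\Gamma_i$ at $\gamma_i(t)$, the formula
$$
u_0\big(\exp_{\gamma_i(t)}\zeta\big)=\int_0^t\xi_i\cdot\dot\gamma_i\,dt'+\xi_i(t)\cdot\zeta
$$
defines a $C^1$ function near $\Gamma_i$. This includes the case where $\Gamma_i$ is a point. We extend $u_0$ to $M$ by a cut-off. The continuous form $\eta=\omega+du_0$ is equal to $p_i$ along $\gamma_i$.

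Let $H(x,\eta_x)=\max_v(\eta_x\cdot v-L(x,v))$, and set $V_0(x)=-H(x,\eta_x)-d(x)$. Then
$$
L_0(x,v)=\big(L(x,v)-\eta_x\cdot v+H(x,\eta_x)\big)+d(x).
$$
The first term is non-negative, and it vanishes exactly when $\partial_vL(x,v)=\eta_x$.
\end{proof}

For $a\in\Rm^k$ and $V\in C^p(M)$, we consider the Tonelli Lagrangian
$$
L_{a,V}=L-\omega-V-\sum_{i=1}^ka_i\ell_i ,
$$
and we set $\epsilon=\max(|a_1|,\ldots,|a_k|,\|V-V_0\|_\infty)$. For $\epsilon\leq1$, these Lagrangians are uniformly bounded from below, so $\alpha(L_{a,V})$ is uniformly bounded from above. By (M4) and the properness of the energy of $L$, there is an integer $n\geq1$ such that all their Mather sets lie in $K_n$. We fix this integer.

\begin{lem}\label{local}
There exists $\epsilon_0\in(0,1]$ such that, if $\epsilon\leq\epsilon_0$, each ergodic Mather measure of $L_{a,V}$ is supported over one of the sets $U_i$.
\end{lem}

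\begin{proof}
On $K_n$, the function $L_{a,V}-du_0$ differs from $L_0$ by $O(\epsilon)$. The minimum of $\int L_0\,d\mu$ on $\mC_n$ is zero, so $\alpha(L_{a,V})=O(\epsilon)$. There is thus a constant $C$ such that
$$
L'=L_{a,V}-du_0+\alpha(L_{a,V})\quad\text{satisfies}\quad|L'-L_0|\leq C\epsilon\ \text{ on }K_n .
$$
Subtracting $u_0$ from the function given by (M5), we get a continuous function $u$ whose increment along a curve is at most the $L'$-action of this curve. Equality holds along the orbits of the Mather set.

Set $\kappa=R^2/(8n)$. We choose $\delta\in(0,R/2)$, and then $\epsilon_0$, such that
$$
2\delta\max_{K_1}L_0\leq\kappa/4,\qquad C\epsilon_0\leq\delta/2,\qquad C\epsilon_0\big(2\delta+\max_i\tau_i\big)\leq\kappa/4 .
$$
Let $N_i$ be the closed $\delta$-neighborhood of $\Gamma_i$, and let $N=\bigcup N_i$. We can go from any point of $N_i$ to any other at unit speed, by first reaching $\Gamma_i$, then following $\gamma_i$ for a time at most $\tau_i$, and then leaving $\Gamma_i$. The $L'$-action of this path is at most $\kappa/2$. So the oscillation of $u$ on $N_i$ is at most $\kappa/2$. On the other hand, we have $L'\geq d/2\geq\delta/2$ on the part of $K_n$ which is not over $N$.

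Let $x(t)$, $t\geq0$, be an orbit of the Mather set. Since $u$ is bounded, this orbit visits $N$ at arbitrarily large times. Among the sets $N_i$ that it visits, we choose one for which $\max_{N_i}u$ is largest, and a time $t_0$ with $x(t_0)\in N_i$. We claim that $x(t)\in U_i$ for all $t\geq t_0$.

Otherwise, let $t_1>t_0$ be the first time when $\dist(x(t_1),\Gamma_i)=R$. Then $d(x(t_1))=R$. Let $t_-$ and $t_+$ be the last time before $t_1$ and the first time after $t_1$ at which the orbit is in $N$. We have $x(t_-)\in N_i$. Between $t_-$ and $t_+$ the function $L'$ is positive along the orbit. Moreover, the orbit spends a time at least $R/(2n)$ in the region $\{d\geq R/2\}$, where $L'\geq R/4$. Therefore
$$
u(x(t_+))\geq u(x(t_-))+\kappa\geq\max_{N_i}u+\kappa/2 ,
$$
which contradicts the choice of $i$. The lemma follows by applying the claim to a typical orbit of the measure.
\end{proof}

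\begin{proof}[Proof of the second point of Theorem \ref{main}]
Let $\mC_n^i$ be the compact set of the measures of $\mC_n$ which are supported over $U_i$. For $b\in\Rm$ and $V\in C(M)$, we set
$$
\alpha_i(b,V)=-\min_{\mu\in\mC^i_n}\int(L-\omega-V-b\,\ell_i)\,d\mu .
$$
This function is continuous, and $1$-Lipschitz in $V$. The function $\alpha_0$ does not depend on $b$, and we write it $\alpha_0(V)$. Since $\ell_l$ vanishes over $U_i$ for $l\neq i$, (M3) and Lemma \ref{local} imply that
\begin{equation}\label{max}
\alpha(L_{a,V})=\max\big(\alpha_0(V),\alpha_1(a_1,V),\ldots,\alpha_k(a_k,V)\big)\qquad\text{when }\epsilon\leq\epsilon_0 .
\end{equation}

By Lemma \ref{model}, we have $\alpha_i(0,V_0)=0$, and the minimizers are the closed measures carried by $(\gamma_i,\dot\gamma_i)$. There is only one such measure, the uniform measure $\bar\mu_i$. For $i\geq1$, it satisfies $\int\ell_i\,d\bar\mu_i=1$. If $\mu_b$ is a minimizer for $\alpha_i(b,V_0)$, then
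$$
b\leq\alpha_i(b,V_0)\leq b\int\ell_i\,d\mu_b ,
$$
and $\mu_b$ tends to $\bar\mu_i$ as $b\to0$. Hence $\alpha_i(b,V_0)=b+o(b)$. We can thus fix $\beta\in(0,\epsilon_0)$ such that
$$
\alpha_i(-\beta,V_0)<-\beta/2\quad\text{and}\quad\alpha_i(\beta,V_0)>\beta/2\qquad\text{for }1\leq i\leq k.
$$

The set $\mU=\{V\in C^p(M):\|V-V_0\|_\infty<\beta/4\}$ is open and not empty. For $V\in\mU$ and $1\leq i\leq k$, we have
$$
\alpha_i(-\beta,V)<\alpha_0(V)<\alpha_i(\beta,V).
$$
So there exists $a_i\in(-\beta,\beta)$ such that $\alpha_i(a_i,V)=\alpha_0(V)$. For this value of $a$, all the terms in \eqref{max} are equal. By (M3), each of the $k+1$ sets $\mC^i_n$ contains a Mather measure of $L_{a,V}$. These measures have disjoint supports, hence $\dim\mM(L_{a,V})\geq k$. Since
$$
L_{a,V}=L-\Big(V+\sum_{i>r}a_i\ell_i\Big)-\Big(\omega+\sum_{i\leq r}a_i\ell_i\Big),
$$
we conclude that $V+\sum_{i>r}a_i\ell_i\in\Sigma^p_k(L)$. We have proved that $\mU\subset\Sigma^p_k(L)+T$.

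Finally, let $P$ be a continuous projection with kernel $T$ onto a closed complement $D$ of $T$ in $C^p(M)$. The set $P(\Sigma^p_k(L))$ contains $P(\mU)$, which is open in $D$. Suppose that $\Sigma^p_k(L)$ is countably rectifiable of codimension $k-r+1$. By Definition \ref{rect}, its image under $P$ is then countably rectifiable of codimension one in $D$, hence meager. This contradicts Baire's theorem.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BB} I. Babenko, F. Balacheff, \emph{Sur la forme de la boule unit\'e de la norme stable unidimensionnelle}, Manuscripta Math. \textbf{119} (2006), 347--358.

\bibitem{BM} F. Balacheff, D. Massart, \emph{Stable norms of non-orientable surfaces}, Ann. Inst. Fourier \textbf{58} (2008), 1337--1369.

\bibitem{Ba} V. Bangert, \emph{Minimal measures and minimizing closed normal one-currents}, Geom. Funct. Anal. \textbf{9} (1999), 413--427.

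\bibitem{Bates} S. M. Bates, \emph{Toward a precise smoothness hypothesis in Sard's theorem}, Proc. Amer. Math. Soc. \textbf{117} (1993), 279--283.

\bibitem{BL} Y. Benyamini, J. Lindenstrauss, \emph{Geometric nonlinear functional analysis, Vol. 1}, Amer. Math. Soc., 2000.

\bibitem{B} P. Bernard, \emph{On the number of Mather measures of Lagrangian systems}, Arch. Ration. Mech. Anal. \textbf{197} (2010), 1011--1031; arXiv:1001.3082.

\bibitem{BC} P. Bernard, G. Contreras, \emph{A generic property of families of Lagrangian systems}, Ann. of Math. \textbf{167} (2008), 1099--1108.

\bibitem{Ca} M. J. Dias Carneiro, \emph{On minimizing measures of the action of autonomous Lagrangians}, Nonlinearity \textbf{8} (1995), 1077--1085.

\bibitem{CZ} C.-Q. Cheng, M. Zhou, \emph{Hyperbolicity of minimal periodic orbits}, arXiv:1302.4889.

\bibitem{CMP} G. Contreras, L. Macarini, G. Paternain, \emph{Periodic orbits for exact magnetic flows on surfaces}, Int. Math. Res. Not. (2004), 361--387.

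\bibitem{F} A. Fathi, \emph{Weak KAM theorem in Lagrangian dynamics}, lecture notes, 2008.

\bibitem{FS} A. Fathi, A. Siconolfi, \emph{Existence of $C^1$ critical subsolutions of the Hamilton-Jacobi equation}, Invent. Math. \textbf{155} (2004), 363--388.

\bibitem{He} G. A. Hedlund, \emph{Geodesics on a two-dimensional Riemannian manifold with periodic coefficients}, Ann. of Math. \textbf{33} (1932), 719--739.

\bibitem{KZ} V. Kaloshin, K. Zhang, \emph{A strong form of Arnold diffusion for two and a half degrees of freedom}, arXiv:1212.1150.

\bibitem{K} A. B. Katok, \emph{Invariant measures of flows on oriented surfaces}, Dokl. Akad. Nauk SSSR \textbf{211} (1973), 775--778.

\bibitem{Mane95} R. Ma\~n\'e, \emph{Ergodic variational methods: new techniques and new problems}, Proceedings of the International Congress of Mathematicians (Z\"urich, 1994), Birkh\"auser, 1995, 1216--1220.

\bibitem{Mane96} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity \textbf{9} (1996), 273--310.

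\bibitem{Ms03} D. Massart, \emph{On Aubry sets and Mather's action functional}, Israel J. Math. \textbf{134} (2003), 157--171.

\bibitem{MsH} D. Massart, \emph{Syst\`emes lagrangiens et fonction $\beta$ de Mather}, habilitation thesis, 2011, arXiv:1102.1264.

\bibitem{Mather} J. N. Mather, \emph{Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. \textbf{207} (1991), 169--207.

\bibitem{PZ} D. Pavlica, L. Zaj\'\i\v cek, \emph{Morse-Sard theorem for d.c. functions and mappings on $\Rm^2$}, Indiana Univ. Math. J. \textbf{55} (2006), 1195--1207.

\bibitem{W} H. Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. \textbf{1} (1935), 514--517.

\bibitem{Z79} L. Zaj\'\i\v cek, \emph{On the differentiation of convex functions in finite and infinite dimensional spaces}, Czechoslovak Math. J. \textbf{29} (1979), 340--348.

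\bibitem{Z08} L. Zaj\'\i\v cek, \emph{On Lipschitz and d.c. surfaces of finite codimension in a Banach space}, Czechoslovak Math. J. \textbf{58} (2008), 849--864.

\end{thebibliography}

\end{document}
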